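\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmh}{\mathrm{h}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{Scenery entropy from sparse samples of RWRS processes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random walk in a random scenery defines a probability-preserving system. Austin proved that, for a fixed walk driven by a H\"older cocycle over a Gibbs measure, a factor map between two such systems cannot increase the entropy of the scenery.

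We give a short proof of this theorem. We observe the process at about $\sqrt N$ of its first $N$ times, along a Cantor-like set fixed in advance, and use elementary inequalities for Shannon entropy. Austin's hypothesis on local times is not needed. The same argument shows that scenery entropy is an invariant for simple random walk in the plane.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Historical overview}

Colour the integers by a stationary process, and let a walker take independent steps $\pm1$. The walker's steps, together with the colouring as seen from the current position, form a probability-preserving system: a \textbf{random walk in random scenery} (RWRS). For i.i.d.\ colours it is a K-automorphism~\cite{Mei74}, and Kalikow~\cite{Kal82} proved that it is not Bernoulli. His argument was extended to smooth examples by Rudolph~\cite{Rud88} and to planar walks by den Hollander and Steif~\cite{dHS97}.

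The Kolmogorov--Sinai entropy of an RWRS is that of the steps alone, so it does not tell different sceneries apart. The entropy of the scenery is nevertheless an invariant. This was shown for one-sided versions of these systems by Heicklen, Hoffman and Rudolph~\cite{HHR00} and Ball~\cite{Bal03}, and for isomorphisms that preserve the walk by Aaronson~\cite{Aar12}. The theorem for arbitrary factor maps is due to Austin~\cite{Aus14}.

Austin's proof introduces `bi-covering numbers' of spaces with two metrics, and bounds them by a multi-scale analysis that develops Kalikow's. It assumes an `Enhanced Invariance Principle' for the local times of the walk. Limit theorems of this kind were later obtained by Bromberg~\cite{Bro14,Bro15}. Lakrec~\cite{Lak19} studied the reconstruction of scenery from a record with adversarial errors, as a possible route to a more direct proof. We know of no earlier proof of the theorem other than Austin's.

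\subsection{Statement of the main results}

Let $\bfY=(Y,\nu,S)$ be a topologically mixing two-sided subshift of finite type, equipped with the Gibbs measure of a H\"older potential. Let $\s:Y\to\bbR$ be a H\"older function with $\int\s\,d\nu=0$ which is not a coboundary. Following~\cite{Aus14}, we call $(\bfY,\s)$ a \textbf{well-distributed pair}; we do not need to normalize its variance.

A \textbf{flow} $\bfX=(X,\mu,T)$ is a jointly measurable, probability-preserving action of $\bbR$ on a standard Borel space. Its entropy is $\rmh(\bfX):=\rmh(T^1)$. We write $\bfY\ltimes_\s\bfX$ for the system
\[R(y,x)=(Sy,T^{\s(y)}x)\quad\hbox{on}\quad(Y\times X,\nu\otimes\mu).\]

\medskip
\noindent\textbf{Theorem A}\quad\emph{Let $(\bfY,\s)$ be a well-distributed pair, and let $\bfX_1$ and $\bfX_2$ be flows. If $\bfY\ltimes_\s\bfX_2$ is a factor of $\bfY\ltimes_\s\bfX_1$, then $\rmh(\bfX_1)\geq\rmh(\bfX_2)$.}
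\medskip

This is Theorem A of~\cite{Aus14} with the Enhanced Invariance Principle removed from the hypotheses. The factor map need not respect the base, and the flows may be non-ergodic or have infinite entropy. We use no result from~\cite{Aus14}, and we do not reprove the formula given there for bi-covering rates. The only limit theorem in our proof is the Berry--Esseen bound for $\s$.

The method also covers the planar case, which is left open in~\cite[Subsection 10.2]{Aus14}.

\medskip
\noindent\textbf{Theorem B}\quad\emph{Let $\bfY$ be the uniform i.i.d.\ process on $\{(\pm1,0),(0,\pm1)\}$, let $\s(y)=y_0$, and let $\bfX_1$ and $\bfX_2$ be probability-preserving actions of $\bbZ^2$. If $\bfY\ltimes_\s\bfX_2$ is a factor of $\bfY\ltimes_\s\bfX_1$, then $\rmh(\bfX_1)\geq\rmh(\bfX_2)$.}

\subsection{An invariant from sparse samples}

In $N$ steps the walker sees about $\sqrt N$ sites. So the scenery should contribute a term of order $\sqrt N$ to the information shared by those $N$ steps and the past. This observation is the starting point of~\cite{Aus14}. The difficulty is that approximating a factor map by a finite code can change the entropy of an $N$-name by $\eps N$, which swamps that term.

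We avoid the difficulty by looking only at a fixed set $K\subseteq[0,N)$ of $\sqrt N/g$ times, where $g$ is a large constant. The errors of a code are stationary, so they now cost only $\eps|K|$. We need two properties of $K$.
\begin{itemize}
\item Windows of a large fixed width around the walker's positions at the times in $K$ cover, on average, at least $c\sqrt N$ sites, where $c$ does not depend on $g$.
\item The joint entropy of those positions is a small multiple of $\sqrt N$.
\end{itemize}
An arithmetic progression spread across $[0,N)$ has only the first property, and an interval has only the second. A union of translates of a discrete Cantor set has both. The average number of covered sites then appears in both our upper bound and our lower bound, so we never have to evaluate it. This is why local times play no part.

Several ingredients come from earlier work. Sampling along a prescribed set of times, so that approximation errors are paid once per sample, is the idea of Kushnirenko's sequence entropy~\cite{Kus67}. Discrete Cantor sets, and the fact that they can be described at a bounded cost per point, are central to~\cite{Aus14}, where they reformulate Kalikow's hierarchy of events. There they are chosen after the trajectory and the errors are known, whereas ours is deterministic. The covering estimate is a discrete form of the classical energy method for Brownian images (see~\cite{Kah85}), and our upper bound is close in spirit to the calculation in~\cite{Aar12}.

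\subsection{Outline of the remaining sections}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:invt} defines the invariant, states Theorem~\ref{thm:rate} about its value, and deduces Theorem A. Section~\ref{sec:upper} proves the upper bound in that theorem. Section~\ref{sec:cantor} establishes the two properties of $K$, and Section~\ref{sec:lower} uses them for the lower bound. Section~\ref{sec:other} proves Theorem B.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropy}

An \textbf{observable} is a measurable function with finitely many values. For an observable $V$ of a system $(Z,\rho,R)$ and a finite set $F\subseteq\bbZ$, let $V^F:=(V\circ R^t)_{t\in F}$. We use the same notation for a flow and a finite set $F\subseteq\bbR$. The entropy rate of $V$ under $R$ is $\rmh(R,V)$.

Besides the chain rule and Fano's inequality~\cite{CT06}, we use the standard relations
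\begin{equation}\label{eq:standard}
\rmh(R,V)\leq\rmh(R,W)+\rmH(V\,|\,W),\qquad \rmH(V^F)\geq|F|\,\rmh(R,V),
\end{equation}
and $\rmh(R^q)=q\,\rmh(R)$; see~\cite[Chapter 4]{Wal82}. The second inequality in~(\ref{eq:standard}) holds because each term in the chain rule for $\rmH(V^F)$ is at least the entropy of $V$ given its whole past. None of these facts requires ergodicity.

Since $\s$ is real-valued, we will have to round the walker's position. Let $\xi$ be an observable of a flow $\bfX$, taking $|\xi|$ values. For $q\in\bbN$ put
\[\delta_q:=\sup_{|u|\leq1/q}\mu\{\xi\circ T^u\neq\xi\},\qquad
\omega_q(\xi):=\max_{0\leq p\leq\delta_q}\big(\rmH(p,1-p)+p\log|\xi|\big).\]
A measurable flow acts strongly continuously on $L^2(\mu)$, so $\omega_q(\xi)\to0$ as $q\to\infty$.

\begin{lem}[Rounding]\label{lem:round}
Let $D$ be an observable on $Y$, and let $I$ be a finite index set determined by $D$. For $i\in I$, let $u_i$ and $v_i$ be measurable real functions of $y$ with $|u_i-v_i|\leq1/q$. Then, under $\nu\otimes\mu$,
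\[\rmH\big((\xi(T^{u_i}x))_{i\in I}\,\big|\,D,\ (\xi(T^{v_i}x))_{i\in I}\big)\leq\omega_q(\xi)\,\sfE|I|.\]
\end{lem}

\begin{proof}
Condition on a value of $D$. Then $x$ still has law $\mu$ and is independent of $y$, so $\xi(T^{u_i}x)\neq\xi(T^{v_i}x)$ with probability at most $\delta_q$. Apply Fano's inequality for each $i$, sum over $I$, and average over $D$.
\end{proof}

\subsection{H\"older cocycles over Gibbs measures}

Until Section~\ref{sec:other}, $(\bfY,\s)$ is a fixed well-distributed pair. Write $\s_t:=\sum_{i=0}^{t-1}\s\circ S^i$, so that $R^t(y,x)=(S^ty,T^{\s_t(y)}x)$. Write $y_I$ for the coordinates of $y$ in an interval $I$.

\begin{lem}\label{lem:base}
There is $C\geq\max\{1,\|\s\|_\infty\}$ such that the following hold for all $n\geq1$.
\begin{enumerate}
\item[(a)] $\rmH(y_{[0,n)})\leq n\,\rmh(\bfY)+C$.
\item[(b)] For each $q\in\bbN$ there is $k$, independent of $n$, such that $y_{[-k,n+k)}=y'_{[-k,n+k)}$ implies $|\s_t(y)-\s_t(y')|\leq1/(2q)$ for $0\leq t\leq n$.
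\item[(c)] $\sfE\max_{0\leq t\leq n}|\s_t|\leq C\sqrt n$.
\item[(d)] $\nu\{|\s_n|\leq a\}\leq Ca/\sqrt n$ for all $a\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\phi$ is the potential, the Gibbs property says that the cylinder of $y_{[0,n)}$ has log-measure $\sum_{i<n}\phi(S^iy)-nP+O(1)$ for a constant $P$. Integrating gives $\rmH(y_{[0,n)})=cn+O(1)$ for a constant $c$, which must be $\rmh(\bfY)$.

(b) By H\"older continuity the difference is $O(\sum_{j\geq k}\theta^j)$ for some $\theta<1$.

(c) We use Gordin's decomposition~\cite{Gor69}. Up to a H\"older coboundary, $\s$ equals a H\"older function $f$ of $y_{[0,\infty)}$. The normalized transfer operator $\mathcal L$ of $\nu$ satisfies $\sfE(f\,|\,y_{[1,\infty)})=(\mathcal Lf)\circ S$, and $\|\mathcal L^jf\|_\infty$ decays exponentially because $\int f\,d\nu=0$; see~\cite[Chapters 1 and 2]{PP90}. Let $v:=\sum_{j\geq1}\mathcal L^jf$ and $\psi:=f+v-v\circ S$. Then $\mathcal L\psi=0$, so the functions $\psi\circ S^i$ are bounded reversed martingale differences. Their partial sums differ from $\s_t$ by $O(1)$, and Doob's $L^2$ inequality gives (c).

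(d) Since $f$ is not a coboundary, the Berry--Esseen theorem for Gibbs measures (\cite{GH88}, \cite[Chapter 4]{PP90}) applies. It says that the distribution function of $n^{-1/2}\sum_{i<n}f\circ S^i$ is uniformly within $O(n^{-1/2})$ of that of a fixed non-degenerate Gaussian. This gives (d) for the sums of $f$, which differ from $\s_n$ by $O(1)$.
\end{proof}

\section{The invariant}\label{sec:invt}

\subsection{Sampled excess entropy}

For an observable $V$ of a system $\bfZ=(Z,\rho,R)$ and $N\in\bbN$, define
\[\Delta_N(V):=\rmH(V)-\rmh(R^N,V).\]
This is the mutual information between $V$ and its past under $R^N$.

\begin{lem}\label{lem:mono}
Any two observables satisfy $\Delta_N(W)\leq\Delta_N(V)+\rmH(W\,|\,V)$.
\end{lem}

\begin{proof}
By~(\ref{eq:standard}),
\[\Delta_N(W)\leq\rmH(W)+\rmH(V\,|\,W)-\rmh(R^N,V),\]
and $\rmH(W)+\rmH(V\,|\,W)=\rmH(V)+\rmH(W\,|\,V)$.
\end{proof}

Given integers $g,d\geq1$, let
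\[N:=g^216^d,\qquad K:=\Big\{g^2\Big(a8^d+\sum_{i=0}^{d-1}e_i8^i\Big)\ \Big|\ a\in\{0,\dots,2^d-1\},\ e_i\in\{0,1\}\Big\}.\]
Thus $K$ consists of $2^d$ equally spaced copies of a discrete Cantor set, and
\[0\in K\subseteq[0,N),\qquad|K|=4^d=\sqrt N/g.\]
We suppress the dependence of $N$ and $K$ on $g$ and $d$.

\begin{dfn}
For $g\in\bbN$, the \textbf{sampled excess entropy} of $\bfZ$ is
\[\ex_g(\bfZ):=\sup_V\ \limsup_{d\to\infty}\frac{\Delta_N(V^K)}{\sqrt N},\]
where $V$ ranges over all observables of $\bfZ$.
\end{dfn}

An observable of a factor lifts to an observable that generates a process with the same law. Hence $\ex_g$ cannot increase under a factor map.

\subsection{Its value for RWRS systems}

For $\ell\in\bbN$, the \textbf{sampled range} of the walk is the random set
\[\Lambda_\ell:=\big\{j\in\bbZ\ \big|\ |j-\lfloor\s_t\rfloor|\leq\ell\ \hbox{for some}\ t\in K\big\}.\]
Define
\[r_g:=\sup_\ell\ \limsup_{d\to\infty}\frac{\sfE|\Lambda_\ell|}{\sqrt N}.\]
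This number depends only on $g$ and $(\bfY,\s)$. Since $|\Lambda_\ell|\leq2\max_{t\leq N}|\s_t|+2\ell+2$, Lemma~\ref{lem:base}(c) gives $r_g\leq2C$. Lemma~\ref{lem:spread} below will show that $r_g\geq1/(11C)$.

\begin{thm}\label{thm:rate}
For every flow $\bfX$,
\[\lim_{g\to\infty}\frac{\ex_g(\bfY\ltimes_\s\bfX)}{r_g}=\rmh(\bfX).\]
\end{thm}

\begin{proof}[Proof of Theorem A from Theorem~\ref{thm:rate}]
The factor map gives $\ex_g(\bfY\ltimes_\s\bfX_1)\geq\ex_g(\bfY\ltimes_\s\bfX_2)$ for every $g$. Divide by $r_g$ and let $g\to\infty$.
\end{proof}

\section{The upper bound}\label{sec:upper}

\begin{prop}\label{prop:upper}
For every $g$ one has $\ex_g(\bfY\ltimes_\s\bfX)\leq r_g\,\rmh(\bfX)$.
\end{prop}

\begin{proof}
We may assume that $h:=\rmh(\bfX)$ is finite. Fix an observable $V$ on $Y\times X$ and $\eps>0$.

\medskip
\emph{Step 1: Choice of parameters.}\quad Rectangles generate the product $\s$-algebra, so there are $k\in\bbN$ and an observable $\xi$ on $X$ with
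\[\rmH\big(V\,\big|\,y_{[-k,k]},\ \xi(x)\big)<\eps.\]
Choose $q$ with $\omega_q(\xi)<\eps$, and increase $k$ so that Lemma~\ref{lem:base}(b) holds for this $q$. Since $q\,\rmh(T^{1/q},\xi)\leq h$, there is $m\in\bbN$ with
\begin{equation}\label{eq:block}
\rmH\big(\xi^{[0,m)\cap q^{-1}\bbZ}\big)\leq m(h+\eps).
\end{equation}
None of these choices depends on $d$.

\medskip
\emph{Step 2: Conditioning on the walk.}\quad Let $U:=y_{[-k,N+k)}$. It generates $\bfY$ under $S^N$, so $\rmh(R^N,U)=N\rmh(\bfY)$. Lemmas~\ref{lem:mono} and~\ref{lem:base}(a) therefore give
\begin{equation}\label{eq:up1}
\Delta_N(V^K)\leq\Delta_N(U)+\rmH(V^K\,|\,U)\leq2k\,\rmh(\bfY)+C+\rmH(V^K\,|\,U).
\end{equation}

By Lemma~\ref{lem:base}(b), for each $t\in K$ there is $\tau_t\in q^{-1}\bbZ$, determined by $U$, with $|\tau_t-\s_t|\leq1/q$. By the choice of $k$ and $\xi$ and stationarity, and then by Lemma~\ref{lem:round},
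\begin{align}
\rmH(V^K\,|\,U)&\leq\eps|K|+\rmH\big((\xi(T^{\s_t}x))_{t\in K}\,\big|\,U\big)\nonumber\\
&\leq2\eps|K|+\rmH\big((\xi(T^{\tau_t}x))_{t\in K}\,\big|\,U\big).\label{eq:up2}
\end{align}

\emph{Step 3: Counting blocks of scenery.}\quad Given $U$, the points $\tau_t$ are constants and $x$ has law $\mu$. Partition $\bbR$ into the blocks $[im,(i+1)m)$, $i\in\bbZ$. By~(\ref{eq:block}), each block that contains some $\tau_t$ contributes at most $m(h+\eps)$ to the last entropy in~(\ref{eq:up2}). All $m$ integers in such a block lie in $\Lambda_{m+1}$, so that entropy is at most $(h+\eps)\sfE|\Lambda_{m+1}|$.

Combining this with~(\ref{eq:up1}) and~(\ref{eq:up2}), we obtain
\[\limsup_{d\to\infty}\frac{\Delta_N(V^K)}{\sqrt N}\leq\frac{2\eps}{g}+(h+\eps)r_g.\]
Now let $\eps\to0$.
\end{proof}

\section{The walk along a discrete Cantor set}\label{sec:cantor}

\begin{lem}[The positions are spread out]\label{lem:spread}
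For every $g$ one has $r_g\geq1/(11C)$.
\end{lem}

\begin{proof}
Fix $s\in K$. In the same copy of the Cantor set, there are $2^i$ points whose highest digit differing from that of $s$ is $e_i$. They are at distance at least $g^28^i/2$ from $s$. For $b\geq1$, at most $2\cdot2^d$ points have a value of $a$ differing from that of $s$ by $b$. They are at distance at least $g^2b8^d/2$ from $s$. Hence
\begin{equation}\label{eq:energy}
\sum_{t\in K\setminus\{s\}}|t-s|^{-1/2}\leq\frac{\sqrt2}{g}\Big(\sum_{i\geq0}2^{-i/2}+2\cdot2^{-d/2}\sum_{b=1}^{2^d}b^{-1/2}\Big)\leq\frac{11}{g}.
\end{equation}

Let $w:=2\ell+1$, and let $n_j$ be the number of $t\in K$ with $|j-\lfloor\s_t\rfloor|\leq\ell$. Then $j\mapsto n_j$ has support $\Lambda_\ell$ and sum $w|K|$. The windows around $\lfloor\s_s\rfloor$ and $\lfloor\s_t\rfloor$ are disjoint unless $|\s_s-\s_t|\leq w$. So stationarity, Lemma~\ref{lem:base}(d) and~(\ref{eq:energy}) give
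\[\sfE\sum_jn_j^2\leq w\sum_{s,t\in K}\nu\{|\s_s-\s_t|\leq w\}\leq w|K|\Big(1+\frac{11Cw}{g}\Big).\]
By the Cauchy--Schwarz inequality on $Y\times\bbZ$,
\[\sfE|\Lambda_\ell|\geq\frac{(w|K|)^2}{\sfE\sum_jn_j^2}\geq\frac{\sqrt N}{g/w+11C}.\]
Divide by $\sqrt N$, and let $d\to\infty$ and then $\ell\to\infty$.
\end{proof}

\begin{lem}[The positions have little entropy]\label{lem:cheap}
For any $q\in\bbN$ and any times $0=t_0<t_1<\dots<t_p$,
\begin{equation}\label{eq:gaps}
\rmH\big((\lfloor q\s_{t_n}\rfloor)_{n\leq p}\big)\leq\sum_{n<p}\log\big(5Cq(t_{n+1}-t_n)\big).
\end{equation}
In particular, $\rmH\big((\lfloor q\s_t\rfloor)_{t\in K}\big)\leq|K|\log(40Cqg^2)$.
\end{lem}

\begin{proof}
The sequence starts at $0$, and its $n$th increment takes at most $2Cq(t_{n+1}-t_n)+3$ values. This proves~(\ref{eq:gaps}).

Now list $K$ in increasing order, so that $t_n$ has index $n=a2^d+\sum_ie_i2^i$. If the binary expansion of $n$ ends in exactly $i$ ones, then $t_{n+1}-t_n\leq g^28^i$. At most $2^{-i-1}|K|$ of the gaps are of this kind. Since $\sum_ii2^{-i-1}=1$, it follows that $\sum_n\log(t_{n+1}-t_n)\leq|K|\log(8g^2)$.
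\end{proof}

\section{The lower bound, completion of the proof}\label{sec:lower}

\begin{prop}\label{prop:lower}
For every observable $\xi$ on $X$ and all $g,q\in\bbN$,
\[\ex_g(\bfY\ltimes_\s\bfX)\geq\big(\rmh(T^1,\xi)-2\omega_q(\xi)\big)r_g-\frac{\log(40Cqg^2)}{g}.\]
\end{prop}

\begin{proof}
Fix $\ell$, and abbreviate $\Lambda:=\Lambda_\ell$ and $\omega:=\omega_q(\xi)$. The observable that we sample is the scenery near the walker:
\[V(y,x):=\xi^{[-\ell-1,\ell+1]\cap q^{-1}\bbZ}(x).\]
It does not depend on $d$. Let $D:=(\lfloor q\s_t\rfloor)_{t\in K}$, and note that $D$ determines every $\lfloor\s_t\rfloor$, $t\in K$, and hence $\Lambda$. We compare $V^K$ with
\[W:=\big(D,\ (\xi(T^jx))_{j\in\Lambda}\big).\]

\emph{Step 1: $W$ has large entropy.}\quad Given $D$, the set $\Lambda$ is fixed and $x$ has law $\mu$. So~(\ref{eq:standard}) gives
\begin{equation}\label{eq:low1}
\rmH(W)=\rmH(D)+\rmH(W\,|\,D)\geq\rmH(D)+\rmh(T^1,\xi)\,\sfE|\Lambda|.
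\end{equation}

\emph{Step 2: The samples almost determine $W$.}\quad For $j\in\Lambda$, let $t$ be the first time in $K$ with $|j-\lfloor\s_t\rfloor|\leq\ell$, and let $u:=j-\lfloor q\s_t\rfloor/q$. Both are determined by $D$ and $j$, and $u\in[-\ell-1,\ell+1]\cap q^{-1}\bbZ$. Hence $\xi(T^{\s_t+u}x)$ can be read from $D$ and $V^K$. Since $|\s_t+u-j|\leq1/q$, Lemma~\ref{lem:round} gives
\begin{equation}\label{eq:low2}
\rmH(W\,|\,V^K)\leq\rmH(D)+\rmH(W\,|\,D,V^K)\leq\rmH(D)+\omega\,\sfE|\Lambda|.
\end{equation}

\emph{Step 3: $W$ has small entropy rate under $R^N$.}\quad The reason is that the iterates of $W$ keep reading the same scenery. For $L\in\bbN$, let
\[D^\ast:=\big(D\circ S^{iN},\ \lfloor q\s_{iN}\rfloor\big)_{0\leq i<L}.\]
By~(\ref{eq:gaps}), $\rmH(D^\ast)\leq L\,\rmH(D)+L\log(5CqN)$. Given $D^\ast$, the sequence $(W\circ R^{iN})_{i<L}$ is determined by the values
\[\xi(T^{\s_{iN}+j}x),\qquad0\leq i<L,\quad j\in\Lambda(S^{iN}y).\]
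By Lemma~\ref{lem:round}, replacing each $\s_{iN}$ here with $\lfloor q\s_{iN}\rfloor/q$ costs at most $L\omega\,\sfE|\Lambda|$ in conditional entropy.

The rounded points $\lfloor q\s_{iN}\rfloor/q+j$ are determined by $D^\ast$. They form a set $F\subseteq q^{-1}\bbZ$, and each is within $\ell+2$ of some $\s_t$ with $0\leq t<LN$. By Lemma~\ref{lem:base}(c), the values of $\xi$ at these points have entropy given $D^\ast$ at most
\[\sfE|F|\log|\xi|\leq\big(2q(C\sqrt{LN}+\ell+2)+1\big)\log|\xi|.\]
Add these three contributions, divide by $L$, and let $L\to\infty$ with $N$ fixed. The result is
\begin{equation}\label{eq:low3}
\rmh(R^N,W)\leq\rmH(D)+\log(5CqN)+\omega\,\sfE|\Lambda|.
\end{equation}

\emph{Step 4: Conclusion.}\quad Lemma~\ref{lem:mono} and~(\ref{eq:low1})--(\ref{eq:low3}) give
\begin{align*}
\Delta_N(V^K)&\geq\rmH(W)-\rmh(R^N,W)-\rmH(W\,|\,V^K)\\
&\geq\big(\rmh(T^1,\xi)-2\omega\big)\sfE|\Lambda_\ell|-\rmH(D)-\log(5CqN).
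\end{align*}
By Lemma~\ref{lem:cheap}, $\rmH(D)\leq(\sqrt N/g)\log(40Cqg^2)$, a bound that does not involve $\ell$. Divide by $\sqrt N$, take the limit superior as $d\to\infty$, and then let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By Proposition~\ref{prop:upper}, each ratio in the theorem is at most $\rmh(\bfX)$. By Proposition~\ref{prop:lower} and Lemma~\ref{lem:spread},
\[\liminf_{g\to\infty}\frac{\ex_g(\bfY\ltimes_\s\bfX)}{r_g}\geq\rmh(T^1,\xi)-2\omega_q(\xi)\]
for all $\xi$ and $q$. Let $q\to\infty$, and take the supremum over $\xi$.
\end{proof}

This completes the proof of Theorem A.

\begin{rmk}\upshape
If $\s$ is integer-valued, the proof also applies when $\bfX$ is an action of $\bbZ$. One takes $q=1$, no rounding occurs, and the terms $\omega_q(\xi)$ disappear. Also, Proposition~\ref{prop:upper} with trivial $\bfX$ shows that $\ex_g$ vanishes on Bernoulli shifts over finite alphabets. So Theorem~\ref{thm:rate} recovers Kalikow's result that the classical RWRS is not Bernoulli.
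\end{rmk}

\section{Random walk in the plane}\label{sec:other}

\begin{proof}[Proof of Theorem B]
We change the sampling set to
\[K:=\Big\{g^2\Big(a4^d+\sum_{i=0}^{d-1}e_i4^i\Big)\ \Big|\ a\in\{0,\dots,2^{2^d}-1\},\ e_i\in\{0,1\}\Big\},\qquad N:=g^24^d2^{2^d}.\]
Let $B_\ell:=[-\ell,\ell]^2\cap\bbZ^2$, $w:=|B_\ell|$ and $\Lambda_\ell:=\{\s_t\,|\,t\in K\}+B_\ell$. Define $\ex_g$ and $r_g$ as before, but with $\sqrt N$ replaced by $M:=g^2|K|$. Note that $M\sim N/\log_2N$ as $d\to\infty$. It suffices to prove Theorem~\ref{thm:rate} with these definitions.

We use two consequences of the local limit theorem~\cite{Spi76}. First, $\nu\{\s_n=j\}\leq C/n$ for an absolute constant $C$. Second, $\sum_{t\leq n}\nu\{\s_t=j\}\sim\pi^{-1}\log n$ for each fixed $j$.

\medskip
\emph{Step 1: The range.}\quad Suppose that the walk enters $j+B_\ell$ before time $n$. By the Markov property, its expected number of visits there before time $2n$ is then at least $(\pi^{-1}-o(1))w\log n$, uniformly in $j$. The numbers of visits sum over $j$ to $2nw$. Hence, for each fixed $\ell$,
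\begin{equation}\label{eq:sausage}
\sfE\big|\{\s_0,\dots,\s_{n-1}\}+B_\ell\big|\leq(2\pi+o(1))\,n/\log n.
\end{equation}
In particular, $r_g<\infty$.

Counting as in~(\ref{eq:energy}) gives, for each $s\in K$,
\[\sum_{t\in K\setminus\{s\}}|t-s|^{-1}\leq\frac2{g^2}\Big(\sum_{i\geq0}2^{-i}+2\cdot2^{-d}\sum_{1\leq b<2^{2^d}}b^{-1}\Big)\leq\frac8{g^2}.\]
Also $\sfE|(\s_s+B_\ell)\cap(\s_t+B_\ell)|\leq Cw^2/|t-s|$ for $s\neq t$. The Cauchy--Schwarz argument of Lemma~\ref{lem:spread} therefore gives $\sfE|\Lambda_\ell|\geq M/(g^2/w+8C)$, and so $r_g\geq1/(8C)$.

\medskip
\emph{Step 2: The upper bound.}\quad The proof of Proposition~\ref{prop:upper} applies with $\tau_t=\s_t$ and with $m\times m$ squares as blocks, where $\rmH(\xi^{[0,m)^2\cap\bbZ^2})\leq m^2(\rmh(\bfX)+\eps)$. It gives $\ex_g(\bfY\ltimes_\s\bfX)\leq r_g\rmh(\bfX)$.

\medskip
\emph{Step 3: The lower bound.}\quad Let $V:=\xi^{B_\ell}$ and $D:=(\s_t)_{t\in K}$. The gaps of $K$ now have mean logarithm at most $\log(4g^2)$, so $\rmH(D)\leq2|K|\log(12g^2)$ as in Lemma~\ref{lem:cheap}. The second inequality in~(\ref{eq:standard}) holds for $\bbZ^2$, by the chain rule in lexicographic order. Hence
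\[\rmH(V^K)\geq\rmH(V^K\,|\,D)\geq\rmh(T,\xi)\,\sfE|\Lambda_\ell|.\]
The first $L$ iterates of $V^K$ under $R^N$ are determined by $(D\circ S^{iN},\s_{iN})_{i<L}$ and the values of $\xi$ on a set of sites that this sequence determines. By~(\ref{eq:sausage}), that set has expected size $o(L)$. So $\rmh(R^N,V^K)\leq\rmH(D)+2\log(3N)$, and therefore
\[\ex_g(\bfY\ltimes_\s\bfX)\geq\rmh(T,\xi)\,r_g-\frac{2\log(12g^2)}{g^2}.\]
Divide by $r_g$, let $g\to\infty$, and take the supremum over $\xi$.
\end{proof}

\begin{thebibliography}{HHR00}

\bibitem[Aar12]{Aar12} J.~Aaronson. Relative complexity of random walks in random sceneries. \emph{Ann. Probab.} 40 (2012), 2460--2482.

\bibitem[Aus14]{Aus14} T.~Austin. Scenery entropy as an invariant of RWRS processes. arXiv:1405.1468.

\bibitem[Bal03]{Bal03} K.~Ball. Entropy and $\s$-algebra equivalence of certain random walks on random sceneries. \emph{Israel J. Math.} 137 (2003), 35--60.

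\bibitem[Bro14]{Bro14} M.~Bromberg. Weak invariance principle for the local times of Gibbs--Markov processes. arXiv:1406.4174.

\bibitem[Bro15]{Bro15} M.~Bromberg. Invariance principle for local time by quasi-compactness. arXiv:1511.01746.

\bibitem[CT06]{CT06} T.~Cover and J.~Thomas. \emph{Elements of Information Theory}, second edition. Wiley, 2006.

\bibitem[dHS97]{dHS97} F.~den Hollander and J.~Steif. Mixing properties of the generalized $T,T^{-1}$-process. \emph{J. Anal. Math.} 72 (1997), 165--202.

\bibitem[GH88]{GH88} Y.~Guivarc'h and J.~Hardy. Th\'eor\`emes limites pour une classe de cha\^{\i}nes de Markov et applications aux diff\'eomorphismes d'Anosov. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 24 (1988), 73--98.

\bibitem[Gor69]{Gor69} M.~Gordin. The central limit theorem for stationary processes. \emph{Dokl. Akad. Nauk SSSR} 188 (1969), 739--741.

\bibitem[HHR00]{HHR00} D.~Heicklen, C.~Hoffman and D.~Rudolph. Entropy and dyadic equivalence of random walks on a random scenery. \emph{Adv. Math.} 156 (2000), 157--179.

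\bibitem[Kah85]{Kah85} J.-P.~Kahane. \emph{Some Random Series of Functions}, second edition. Cambridge University Press, 1985.

\bibitem[Kal82]{Kal82} S.~Kalikow. $T,T^{-1}$ transformation is not loosely Bernoulli. \emph{Ann. of Math.} 115 (1982), 393--409.

\bibitem[Kus67]{Kus67} A.~Kushnirenko. On metric invariants of entropy type. \emph{Russian Math. Surveys} 22:5 (1967), 53--61.

\bibitem[Lak19]{Lak19} T.~Lakrec. Scenery reconstruction for random walk on random scenery systems. arXiv:1909.07470.

\bibitem[Mei74]{Mei74} I.~Meilijson. Mixing properties of a class of skew-products. \emph{Israel J. Math.} 19 (1974), 266--270.

\bibitem[PP90]{PP90} W.~Parry and M.~Pollicott. \emph{Zeta Functions and the Periodic Orbit Structure of Hyperbolic Dynamics}. Ast\'erisque 187--188, 1990.

\bibitem[Rud88]{Rud88} D.~Rudolph. Asymptotically Brownian skew products give non-loosely Bernoulli K-automorphisms. \emph{Invent. Math.} 91 (1988), 105--128.

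\bibitem[Spi76]{Spi76} F.~Spitzer. \emph{Principles of Random Walk}, second edition. Springer, 1976.

\bibitem[Wal82]{Wal82} P.~Walters. \emph{An Introduction to Ergodic Theory}. Springer, 1982.

\end{thebibliography}

\end{document}
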